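\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\iO}{\int_\Omega}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\quad}

\title{The anisotropic Cahn--Hilliard equation\\ in the sharp interface limit:\\[0.5ex]
Convergence to the Mullins--Sekerka problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
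\maketitle

\begin{abstract}
\noindent
We study the sharp interface limit of the Cahn--Hilliard equation with an even anisotropic gradient energy and constant mobility, on a flat torus of arbitrary dimension. For initial data of bounded energy, solutions converge along a subsequence to a varifold solution of the anisotropic Mullins--Sekerka problem. The result is global in time and does not assume that the diffuse energies converge to the perimeter. We also prove equipartition of energy and show that the limiting interfaces are integral varifolds, up to an average over oscillations in time. The proof rests on two estimates. The first pairs the anisotropic operator with a second monotone operator and bounds the positive part of the discrepancy by a power of the interface width. The second is an entropy inequality along the heat flow, which replaces the monotonicity formula of the isotropic theory.
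\end{abstract}

\section{Introduction}

The Cahn--Hilliard equation
\[
\partial_t\ph=\Delta\mu,\qquad \mu=-\eps\Delta\ph+\tfrac1\eps\psi'(\ph)
\]
is the standard diffuse interface description of phase separation in a binary mixture. Here $\psi$ is a double-well potential, and $\eps>0$ measures the width of the layer between the phases $\ph\approx\pm1$. Pego \cite{Pego} showed formally that the layer follows the Mullins--Sekerka law as $\eps\to0$. Alikakos, Bates and Chen \cite{ABC} proved this for as long as the limit flow is smooth.

The first result valid beyond singularities is due to Chen \cite{Chen}, who obtained convergence to a varifold solution. His main step is to show that the positive part of the \emph{discrepancy}, the difference between gradient energy and potential energy, vanishes in the limit. Vanishing of the whole discrepancy and integrality of the limiting varifold were proved in \cite{HT} for constant chemical potentials. They were proved in \cite{Ton,RT} for potentials bounded in $W^{1,p}$ with $p>d/2$, which covers the Cahn--Hilliard equation for $d\le3$. These works rely on the monotonicity formula for the area. For weak solutions of the limit problem itself, we refer to \cite{LS,Roger,HS}.

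In crystalline materials the energy of an interface depends on its orientation. Following Taylor and Cahn \cite{TC}, one then uses the free energy
\[
E_\eps(\ph)=\iO \eps A(\nabla\ph)+\frac1\eps\psi(\ph),\qquad A=\tfrac12\gamma^2,
\]
where the norm $\gamma$ is the surface energy density. The expected limit is the anisotropic Mullins--Sekerka problem
\begin{equation}\label{MS}
\Delta\mu=0\ \text{ off }\Gamma_t,\qquad
2\mathcal V=[\partial_n\mu]\quad\text{and}\quad 2\mu=c_0\Div_{\Gamma_t}\gamma'(n)\ \text{ on }\Gamma_t .
\end{equation}
In \eqref{MS}, $\Gamma_t$ is the boundary of the phase $\{\ph=1\}$, $n$ is its outer normal, $\mathcal V$ is its normal velocity, and $c_0$ is a constant determined by $\psi$.

To our knowledge, the anisotropic counterpart of Chen's theorem has remained open. The last condition in \eqref{MS}, the Gibbs--Thomson law, was derived in \cite{GK,CNP} for minimizers or under the assumption that the diffuse energies converge to the anisotropic perimeter. The same assumption underlies the convergence results of Laux, Stinson and Ullrich \cite{LSU} for the Allen--Cahn equation, and of Elbar and Poiatti \cite{EP} for a Cahn--Hilliard equation with disparate mobility. De Rosa and Pigati \cite{DRP} obtained integral varifolds as limits of critical points of bounded Morse index by exploiting stability; see also \cite{ChenLan}. For recent progress on anisotropic mean curvature flow at the sharp interface level, see \cite{ADMS}.

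Three tools are missing for the Cahn--Hilliard equation. There is no maximum principle. The dissipation controls $\mu$ only in $H^1$, so it gives no direct bound on the diffuse curvature. Finally, anisotropic energies have no monotonicity formula \cite{Allard74}.

Our starting point is the estimate on which Garcke, Knopf and Signori \cite{GKS} built their existence theory for degenerate mobilities. They showed by difference quotients that on a torus the monotonicity of $A'$ gives
\begin{equation}\label{key}
\iO \Div A'(\nabla\ph)\,\Div(\nabla\ph)\ \ge\ c_A\iO|D^2\ph|^2 ,
\end{equation}
although $A'$ need not be differentiable. We use \eqref{key} as it stands, and we also use it with $\nabla\ph$ in the second factor replaced by another monotone field. This field is $A'(\nabla\ph)$, cut off to the region where the discrepancy is positive. For this choice all terms containing $\psi'$ cancel, and the positive part of the discrepancy turns out to be $O(\eps^{1/5})$. This is an integral version of Modica's gradient bound \cite{Modica}, whose pointwise anisotropic form is proved in \cite{CFV}.

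The algebraic rate allows us to treat the stress tensor as an almost divergence-free field at all scales above $\eps$. We let it evolve by the heat flow and prove that an entropy of the energy density is almost monotone. This yields equipartition and a lower density bound. The rank condition that we use is the atomic condition of \cite{DDG}. Heat flow monotonicity is a familiar tool in harmonic analysis \cite{BCT}, and concentration in divergence-free fields is studied in \cite{DPR,GR}.

We now specify the problem. On a flat torus $\Omega$ and for a final time $T>0$, we set $Q:=\Omega\times(0,T)$ and consider
\begin{subequations}\label{Sys}
\begin{alignat}{2}
&\partial_t\ph_\eps=\Delta\mu_\eps &\qquad&\text{in }Q,\label{Sys1}\\
&\mu_\eps=-\eps\Div A'(\nabla\ph_\eps)+\tfrac1\eps\psi'(\ph_\eps)&&\text{in }Q,\label{Sys2}\\
&\ph_\eps|_{t=0}=\ph_{0,\eps}&&\text{in }\Omega .
\end{alignat}
\end{subequations}
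Section~2 lists the assumptions and the notation. Section~3 states the convergence theorem together with the stationary compactness theorem behind it. Both are proved in Section~4. The Appendix contains an elementary lemma on averages of projections.

\section{Preliminaries}

\subsection{Assumptions}

The following hypotheses are in force.
\begin{enumerate}[label=(A\arabic*),topsep=0.5ex]
\item $\Omega$ is a flat torus of dimension $d\ge2$, and $T>0$ is arbitrary.
\item The function $A\in C^{1,1}(\R^d)$ is positive on $\R^d\setminus\{0\}$ and satisfies $A(rp)=r^2A(p)$ for all $r\in\R$. In particular, $A$ is even. For some $c_A>0$,
\[
(A'(p)-A'(q))\cdot(p-q)\ge c_A|p-q|^2\qquad\text{for all }p,q\in\R^d .
\]
Thus $\gamma:=\sqrt{2A}$ is a norm with strictly convex unit ball, of class $C^1$ away from the origin.
\item The potential is $\psi(r)=\frac14(1-r^2)^2$, and $c_0:=\int_{-1}^1\sqrt{2\psi}$.
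\item The initial data $\ph_{0,\eps}\in H^1(\Omega)\cap L^4(\Omega)$ satisfy $E_\eps(\ph_{0,\eps})\le E_0$. Their mean values lie in a fixed compact subset of $(-1,1)$.
\end{enumerate}

On functions of given mean value, $E_\eps$ is lower semicontinuous and semiconvex with respect to the $H^{-1}$-norm. By the theory of gradient flows \cite{Brezis}, system \eqref{Sys} therefore has a unique weak solution with
\[
\ph_\eps\in H^1(0,T;H^1(\Omega)^*)\cap L^\infty(0,T;H^1(\Omega)\cap L^4(\Omega)),\qquad \mu_\eps\in L^2(0,T;H^1(\Omega)).
\]
This solution conserves the mean value and satisfies
\begin{equation}\label{EDI}
E_\eps(\ph_\eps(t_2))+\int_{t_1}^{t_2}\!\iO|\nabla\mu_\eps|^2=E_\eps(\ph_\eps(t_1))\qquad\text{for }0\le t_1\le t_2\le T .
\end{equation}

\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $f_\pm$ for the positive and negative parts of $f$. For vector and matrix fields, $(\nabla X)_{ij}=\partial_jX_i$ and $(\Div S)_i=\partial_jS_{ij}$, with summation over repeated indices. The heat kernel of $\R^d$ is $G_s$, and it acts on periodic functions by convolution.

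Let $\PP$ be the space of lines through the origin of $\R^d$, represented by unit vectors $\pm\nu$. For $\nu\in\PP$ we define the rank-one projection
\[
\Pi(\nu):=\frac{\nu\otimes\gamma'(\nu)}{\gamma(\nu)} .
\]
Given $\ph$ and $\eps$, we put $\nu:=\nabla\ph/|\nabla\ph|$, and we let $\nu$ be a fixed unit vector where $\nabla\ph=0$. The energy density, the discrepancy and the stress tensor are
\begin{gather*}
e:=\eps A(\nabla\ph)+\tfrac1\eps\psi(\ph),\qquad \xi:=\eps A(\nabla\ph)-\tfrac1\eps\psi(\ph),\\
S:=eI-\eps\nabla\ph\otimes A'(\nabla\ph)=eI-(e+\xi)\Pi(\nu).
\end{gather*}

A \emph{varifold} is a finite measure $V$ on $\Omega\times\PP$. Its anisotropic first variation is
\[
\delta V(X):=\int\big(I-\Pi(\nu)\big):\nabla X\,dV,\qquad X\in C^1(\Omega;\R^d).
\]
The varifold associated with $\ph$ is $V_\eps(\ph):=e\,dx\otimes\delta_{\nu(x)}$. Its total mass is $E_\eps(\ph)$.

For $\ph\in BV(\Omega;\{\pm1\})$, we denote by $\Gamma(\ph)$ the reduced boundary of $\{\ph=1\}$ and set $E(\ph):=c_0\int_{\Gamma(\ph)}\gamma(n)\,d\HH$.

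\begin{definition}\label{DEF}
Let $\ph\in BV(\Omega;\{\pm1\})$. A varifold $V$ and a function $m\in H^1(\Omega)$ form an \emph{integral pair for $\ph$} if the following two conditions hold.
\begin{enumerate}[label=(\roman*),topsep=0.5ex]
\item There are a countably $(d-1)$-rectifiable set $\Sigma\supset\Gamma(\ph)$ with normal $n$ and a function $N:\Sigma\to\{1,2,\dots\}$ such that
\[
V=c_0N\gamma(n)\,\HH\res\Sigma\otimes\delta_{n(x)} .
\]
Up to $\HH$-null sets, $N$ is odd on $\Gamma(\ph)$ and even on $\Sigma\setminus\Gamma(\ph)$.
\item The Gibbs--Thomson law holds in the form
\begin{equation}\label{GT}
\delta V(X)=\iO\ph\Div(mX)\qquad\text{for all }X\in C^1(\Omega;\R^d).
\end{equation}
\end{enumerate}
\end{definition}

\section{Main results}

Our main theorem identifies the limit of \eqref{Sys} as $\eps\to0$.

\begin{theorem}\label{THM:DYN}
Suppose that \textup{(A1)--(A4)} hold. Every sequence $\eps\to0$ has a subsequence for which there are $\ph\in C^0([0,T];L^2(\Omega))$ with values in $BV(\Omega;\{\pm1\})$, a function $\mu\in L^2(0,T;H^1(\Omega))$, varifolds $V_t$ and a nonincreasing function $\mathcal E$ with the following properties.
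\begin{enumerate}[label=\textup{(\roman*)},topsep=0.5ex]
\item We have
\begin{alignat*}{2}
\ph_\eps&\to\ph&&\text{in }C^0([0,T];L^2(\Omega)),\\
\mu_\eps&\to\mu&&\text{weakly in }L^2(0,T;H^1(\Omega)),\\
V_\eps(\ph_\eps(t))\,dt&\to V_t\,dt\quad&&\text{weakly-star as measures},\\
\xi_\eps&\to0&&\text{in }L^1(Q),
\end{alignat*}
and $E_\eps(\ph_\eps(t))\to\mathcal E(t)$ for every $t\in[0,T]$.
\item The triple $(\ph,\mu,V)$ is a varifold solution of \eqref{MS}. That is, for almost all $t$,
\begin{align}
\langle\partial_t\ph,\zeta\rangle&=-\iO\nabla\mu\cdot\nabla\zeta&&\text{for all }\zeta\in H^1(\Omega),\label{WF1}\\
\delta V_t(X)&=\iO\ph\Div(\mu X)&&\text{for all }X\in C^1(\Omega;\R^d),\label{WF2}
\end{align}
and $V_t(\Omega\times\PP)=\mathcal E(t)\ge E(\ph(t))$. Moreover,
\begin{equation}\label{WF3}
\mathcal E(t_2)+\int_{t_1}^{t_2}\!\iO|\nabla\mu|^2\le\mathcal E(t_1)\qquad\text{for }0\le t_1\le t_2\le T.
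\end{equation}
\item For almost all $t$, the pair $(V_t,\mu(t))$ is the barycenter of a probability measure concentrated on integral pairs $(V,m)$ for $\ph(t)$ with $V(\Omega\times\PP)=\mathcal E(t)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{THM:DYN} follows from a statement about equation \eqref{Sys2} alone.

\begin{theorem}\label{THM:STAT}
Suppose that \textup{(A1)--(A3)} hold, and let $\Lambda\ge1$. Let $\ph_\eps\in H^1(\Omega)\cap L^4(\Omega)$ and $\mu_\eps\in H^1(\Omega)$ satisfy \eqref{Sys2} in the sense of distributions on $\Omega$, with
\[
E_\eps(\ph_\eps)\le\Lambda,\qquad\|\mu_\eps\|_{H^1(\Omega)}\le\Lambda .
\]
\begin{enumerate}[label=\textup{(\roman*)},topsep=0.5ex]
\item There is a constant $C=C(\Omega,A,\Lambda)$ such that, for $0<\eps\le\frac12$,
\[
\iO(\xi_\eps)_+\le C\eps^{1/5},\qquad \iO(\xi_\eps)_-\le C|\log\eps|^{-1/2}.
\]
\item As $\eps\to0$ along a subsequence, $\ph_\eps\to\ph$ in $L^2(\Omega)$, $\mu_\eps\to m$ weakly in $H^1(\Omega)$, and $V_\eps(\ph_\eps)\to V$ weakly-star. Here $\ph\in BV(\Omega;\{\pm1\})$, and $(V,m)$ is an integral pair for $\ph$.
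\end{enumerate}
\end{theorem}

Theorem~\ref{THM:DYN} extends the convergence theorem of \cite{Chen} to anisotropic energies, and it adds equipartition and integrality in every dimension. As far as we know, these two properties are new for $d\ge4$ even when $A=\frac12|\cdot|^2$. At times when $\mathcal E(t)=E(\ph(t))$, item (iii) forces $\Sigma=\Gamma(\ph(t))$ and $N=1$. Then \eqref{WF2} is the usual $BV$ formulation of the Gibbs--Thomson law.

As in the isotropic case, we do not exclude hidden interfaces, that is, points with $N\ge2$. Nor do we exclude fast oscillations in time, which are the reason for the average in (iii). For the isotropic energy and $d\le3$, it is shown in \cite{RT} that the trace of $m$ on $\Gamma(\ph)$ is determined by $\ph$ alone. We do not prove an analogue of this. Our proof uses both the evenness of $A$ and the absence of a boundary.

\section{Convergence to the sharp interface model}

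We first derive second order bounds and estimate $\xi_+$. We then use the heat flow to estimate $\xi_-$ and the density of the energy measure. Rectifiability and integrality follow from these estimates, and the evolution is treated last.

Until the end of Subsection~\ref{SS:LIM}, we work in the setting of Theorem~\ref{THM:STAT}. We drop the index $\eps$ whenever $\eps$ is fixed. The letters $c$ and $C$ denote positive constants depending only on $\Omega$, $A$ and $\Lambda$. Since $|\xi|\le e$, we may assume that $\eps$ is small.

\subsection{Uniform bounds}

Let $\Phi(r):=\int_0^r\sqrt{2\psi}$. Then $\gamma(\nabla\Phi(\ph))\le e$ and $|r_1-r_2|^2\le C|\Phi(r_1)-\Phi(r_2)|$. Hence the energy bound alone implies
\begin{equation}\label{TRANS}
\|\ph\|_4\le C,\qquad\|\ph(\cdot+h)-\ph\|_2^2\le C|h|\quad\text{for all }h\in\R^d .
\end{equation}
We shall use the decreasing function $\ell$ and the weight $L$ given by
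\[
\ell(z):=\log(1+1/z),\qquad L:=\ell\big(\max\{\psi(\ph),\eps^2\}\big).
\]

\begin{lemma}\label{LEM:UNI}
We have $\ph\in H^2(\Omega)$, $A'(\nabla\ph)\in H^1(\Omega;\R^d)$ and $\psi'(\ph)\in L^2(\Omega)$. Moreover, for all $\eta>0$,
\begin{gather}
\iO\eps^3|D^2\ph|^2+\eps\ph^2|\nabla\ph|^2\le C,\label{H2}\\
\int_{\{|\ph|>1-\eta\}}e\le C(\eta+\eps),\qquad\int_{\{|\ph|>1\}}\psi'(\ph)^2\le\eps^2\|\mu\|_2^2,\label{WELL}\\
\iO eL\le C.\label{LOG}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{H2} we follow \cite{GKS}. Let $\partial_j^{\pm h}$ be the forward and backward difference quotients. We test \eqref{Sys2} with $-\partial_j^{-h}\partial_j^{+h}\ph$ and use the strong monotonicity of $A'$ to get
\[
\eps c_A\|\partial_j^{+h}\nabla\ph\|_2^2+\frac1\eps\iO\partial_j^{+h}(\ph^3)\,\partial_j^{+h}\ph
\le\frac1\eps\|\partial_j\ph\|_2^2+\|\mu\|_2\|\partial_j^{+h}\nabla\ph\|_2 .
\]
The second integrand is nonnegative. Young's inequality and Fatou's lemma give \eqref{H2}. As $A'$ is Lipschitz continuous, $A'(\nabla\ph)\in H^1$, and then $\psi'(\ph)\in L^2$ by \eqref{Sys2}.

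For \eqref{WELL} we argue as in \cite{Chen}, and we may assume $\eta\le\frac14$. Let $g(r):=r\max\{r^2-1,(1-\eta)^2-1\}$. For $|r|>1-\eta$ we have $g=\psi'$, $g'\ge\frac12$ and $\frac12\psi'^2\ge\psi$. For $|r|<1-\eta$ we have $g'\ge-2\eta$. Everywhere, $\psi'g\ge g^2$. We test \eqref{Sys2} with $g(\ph)$, first truncating $\ph$ at a large level. Since $\mu g\le\frac\eps2\mu^2+\frac1{2\eps}g^2$, we obtain
\[
\int_{\{|\ph|>1-\eta\}}\eps A(\nabla\ph)+\frac1{2\eps}\psi'(\ph)^2\le\frac\eps2\|\mu\|_2^2+4\eta\Lambda .
\]
This proves the first bound in \eqref{WELL}. The second follows as $\eta\to0$.

Finally, $\{\psi(\ph)<r\}\subset\{|\ph|>1-2\sqrt r\}$, so that
\[
\iO eL=\int_{\eps^2}^\infty\frac1{r(1+r)}\int_{\{\psi(\ph)<r\}}e\;dr\le C\int_0^\infty\frac{dr}{\sqrt r\,(1+r)} .\qedhere
\]
\end{proof}

By Lemma~\ref{LEM:UNI}, the stress tensor belongs to $W^{1,1}(\Omega)$. A direct computation gives
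\begin{equation}\label{DIVS}
\Div S=\mu\nabla\ph=\nabla(\mu\ph)-\ph\nabla\mu .
\end{equation}

\subsection{The positive part of the discrepancy}

\begin{proposition}\label{PROP:POS}
We have $\iO\xi_+\le C\eps^{1/5}$.
\end{proposition}

\begin{proof}
In the first three steps we work on the torus $\Omega/\eps$ with $u(x):=\ph(\eps x)$ and $f(x):=\eps\mu(\eps x)$. We write $p:=\nabla u$ and $a:=A'(p)$. We abbreviate $A(p)$, $\psi(u)$ and $\psi'(u)$ by $A$, $\psi$ and $\psi'$. Then
\[
\Div a=\psi'-f,\qquad a\cdot p=2A,\qquad\nabla A=D^2u\,a .
\]

\step{Step 1: A substitute for the Hessian of $A$}
There is a bounded field $\mathsf H$ of symmetric positive semidefinite matrices such that
\begin{equation}\label{HESS}
\nabla a=\mathsf H\,D^2u,\qquad\mathsf Hp=a\qquad\text{almost everywhere}.
\end{equation}
To see this, let $A_k$ be mollifications of $A$ at scale $1/k$. The fields $A_k''(p)$ are bounded, and we let $\mathsf H$ be a weak-star limit in $L^\infty$. We have $\nabla(A_k'(p))=A_k''(p)D^2u$. By Euler's identity for $A'$, also $A_k''(p)p=A_k'(p)+O(1/k)$. Passing to the limit gives \eqref{HESS}.

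\step{Step 2: Pairing with a second monotone field}
Fix $\delta>0$, and set
\[
\zeta:=A-\psi,\qquad U:=\{\zeta>\delta\},\qquad\rho:=\frac{(\zeta-\delta)_+}{A}\in[0,1],\qquad B:=\rho a ,
\]
with $\rho=0$ outside $U$. Put $q:=\nabla\zeta$, so that $\nabla A=q+\psi'p$. The gradient of $\rho$ vanishes almost everywhere outside $U$, and on $U$
\[
\nabla\rho=\frac{(1-\rho)q-\rho\psi'p}{A}.
\]
In particular $|a||\nabla\rho|\le C(|D^2u|+|\psi'|)$, and hence $B\in H^1$. By periodicity,
\begin{equation}\label{PAIR}
\int\Div a\,\Div B=\int\tr(\nabla a\,\nabla B).
\end{equation}

On $U$ we introduce the semidefinite product $\langle v,w\rangle:=v\cdot\mathsf Hw/(2A)$, for which $\langle p,p\rangle=1$. We set $y:=\langle q,p\rangle=a\cdot q/(2A)$. Then
\begin{equation}\label{DIVB}
\Div B=2(1-\rho)y-\rho\psi'-\rho f ,
\end{equation}
and therefore
\begin{equation}\label{LHS}
\Div a\,\Div B=2(1-\rho)\psi'y-\rho\psi'^2-2(1-\rho)fy+\rho f^2 .
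\end{equation}
On the other hand, \eqref{HESS} gives $\tr(\nabla a\,\nabla B)=\rho\tr\big((\nabla a)^2\big)+\nabla\rho\cdot\mathsf H\nabla A$. Applying the symmetric matrix $\mathsf H^{1/2}D^2u\,\mathsf H^{1/2}$ to the vector $\mathsf H^{1/2}p$, we find
\[
\tr\big((\nabla a)^2\big)=\big|\mathsf H^{1/2}D^2u\,\mathsf H^{1/2}\big|^2\ge\langle\nabla A,\nabla A\rangle=\langle q,q\rangle+2\psi'y+\psi'^2 .
\]
Furthermore,
\[
\nabla\rho\cdot\mathsf H\nabla A=2(1-\rho)\langle q,q\rangle+2(1-2\rho)\psi'y-2\rho\psi'^2 .
\]
Since $\langle q,q\rangle\ge y^2$, it follows that
\begin{equation}\label{RHS}
\tr(\nabla a\,\nabla B)\ge(2-\rho)y^2+2(1-\rho)\psi'y-\rho\psi'^2 .
\end{equation}
When \eqref{LHS} and \eqref{RHS} are inserted into \eqref{PAIR}, the terms containing $\psi'$ cancel. With $2|fy|\le f^2+y^2$, we are left with
\begin{equation}\label{YF}
\int_Uy^2\le\int_Uf^2 .
\end{equation}

\step{Step 3: Removing the derivative}
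Let $v$ be the truncation of $u$ at the levels $\pm1$. We have $\int\Div(vB)=0$ and $p\cdot B=2(\zeta-\delta)_+$. Also, $v\psi'\le0$ where $|u|\le1$. Hence \eqref{DIVB}, \eqref{YF} and the second bound in \eqref{WELL} yield
\[
2\int_{\{|u|<1\}}(\zeta-\delta)_+\le\int_U\big(2|y|+|f|\big)+\int_{U\cap\{|u|>1\}}|\psi'|\le4|U|^{1/2}\Big(\int f^2\Big)^{1/2}.
\]

\step{Step 4: Conclusion}
We return to $\Omega$, where $\zeta$ corresponds to $\eps\xi$. The set $\{\eps\xi>\delta\}$ has measure at most $\eps\Lambda/\delta$. Thus Step~3 gives
\[
\int_{\{|\ph|<1\}}\Big(\xi-\frac\delta\eps\Big)_+\le C\Big(\frac\eps\delta\Big)^{1/2}.
\]
On $\{|\ph|\le1-\eta\}$ we have $\psi(\ph)\ge\eta^2/4$, so this set has measure at most $4\eps\Lambda/\eta^2$. Together with \eqref{WELL}, we obtain
\[
\iO\xi_+\le C\Big(\eta+\eps+\Big(\frac\eps\delta\Big)^{1/2}+\frac\delta{\eta^2}\Big).
\]
It remains to choose $\eta=\eps^{1/5}$ and $\delta=\eps^{3/5}$.
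\end{proof}

\subsection{An entropy inequality along the heat flow}

Let $\theta=\theta_s:=G_s*e$. The quantity $\sqrt s\,\theta_s$ is a weighted $(d-1)$-dimensional density of the energy at scale $\sqrt s$. The next result shows that this density is small only on a set carrying little energy.

\begin{proposition}\label{PROP:ENT}
We have $\iO\xi_-\le C|\log\eps|^{-1/2}$ and
\begin{equation}\label{ENT}
\iO\theta_s\,\ell(\sqrt s\,\theta_s)\le C\qquad\text{for all }s\in[\eps^2,1].
\end{equation}
\end{proposition}

\begin{proof}
We may assume $e\not\equiv0$, so that $\theta$ is smooth and positive for $s>0$.

\step{Step 1: The smallest scale}
We first prove \eqref{ENT} for $s=\eps^2$. Since $\psi'(r)^2=4r^2\psi(r)$, estimate \eqref{H2} gives
\[
\eps^2\iO\frac{|\nabla e|^2}e\le C\iO\eps^3|D^2\ph|^2+\eps\ph^2|\nabla\ph|^2\le C .
\]
By Jensen's inequality,
\[
\frac d{ds}\iO\theta\,\ell(\eps\theta)=\iO\frac{|\nabla\theta|^2}{\theta(1+\eps\theta)^2}\le\iO\frac{|\nabla e|^2}e .
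\]
It therefore suffices to bound $\iO e\,\ell(\eps e)$. Where $e>\eps$, we have $\ell(\eps e)\le L$, and \eqref{LOG} applies. Where $e\le\eps$, we have $e\,\ell(\eps e)\le\eps\,\ell(\eps^2)\le1$, because $z\ell(z)$ is increasing.

\step{Step 2: The direction of the stress}
We set
\[
S^\sharp:=S+\xi_+\Pi(\nu)=eI-(e-\xi_-)\Pi(\nu),\qquad\tau:=\frac{G_s*S^\sharp}\theta .
\]
Since $0\le\xi_-\le e$, the matrix $\tau$ belongs to the compact set $\mathcal K$ of Lemma~\ref{LEM:APP}, with $\varsigma=(G_s*\xi_-)/\theta$. Both $\theta$ and $\theta\tau$ solve the heat equation. Hence $\frac d{ds}\iO\theta|\tau|^2=-2\iO\theta|\nabla\tau|^2$, and so
\begin{equation}\label{TAU}
\int_{\eps^2}^1\iO\theta|\nabla\tau|^2\,ds\le C .
\end{equation}

Next let $F:=\Div(\theta\tau)$. By \eqref{DIVS},
\[
F=\nabla G_s*(\mu\ph)-G_s*(\ph\nabla\mu)+\Div G_s*(\xi_+\Pi(\nu)).
\]
Estimate \eqref{TRANS} shows that translation by $h$ changes $\mu\ph$ by at most $C(|h|^{1/2}+|h|)$ in $L^1$. As $\nabla G_s$ has integral zero, Proposition~\ref{PROP:POS} gives
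\[
\|F\|_1\le C\big(s^{-1/4}+s^{-1/2}\eps^{1/5}\big)\le Cs^{-2/5}\qquad\text{for }s\in[\eps^2,1].
\]
From $\tau\nabla\theta=F-\theta\Div\tau$ we deduce the pointwise bound
\[
\frac{|\tau\nabla\theta|^2}\theta\le C|\nabla\log\theta|\,|F|+C\theta|\nabla\tau|^2 .
\]
We use this bound where $|\nabla\log\theta|\le K:=s^{-11/20}$. Elsewhere, the left-hand side is at most $CK^{-2}\theta|\nabla\log\theta|^4$. Jensen's inequality gives
\[
\iO\theta|\nabla\log\theta|^4\le\Lambda\int_{\R^d}G_s|\nabla\log G_s|^4\le Cs^{-2}.
\]
Altogether, by \eqref{TAU},
\begin{equation}\label{TANG}
\int_{\eps^2}^1\iO\frac{|\tau\nabla\theta|^2}\theta\,ds\le C+C\int_0^1\big(s^{-19/20}+s^{-9/10}\big)\,ds\le C .
\end{equation}

\step{Step 3: Almost monotonicity}
Estimate \eqref{TANG} controls $\nabla\theta$ in all directions but one. The remaining direction is handled by a Harnack inequality. For $j\in\{0,1\}$, we define
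\[
H_j(s):=\iO\theta\log\frac{\sqrt s\,\theta}{1+j\sqrt s\,\theta},\qquad
\beta:=\frac1{1+j\sqrt s\,\theta},\qquad Z:=\int_0^\theta\frac{dr}{1+j\sqrt s\,r}.
\]
Then $0<\beta\le1$, $0\le Z\le\theta$ and $\nabla Z=\beta\nabla\theta$. Moreover,
\begin{equation}\label{HPRIME}
H_j'=\frac1{2s}\iO\beta\theta-\iO\beta^2\frac{|\nabla\theta|^2}\theta .
\end{equation}
The Cauchy--Schwarz inequality gives the matrix Harnack inequality \cite{Hamilton}
\[
D^2\theta+\frac\theta{2s}I=\int_{\R^d}\frac{z\otimes z}{4s^2}G_s(z)\,e(\cdot-z)\,dz\ \ge\ \frac{\nabla\theta\otimes\nabla\theta}\theta .
\]
Since $D^2Z=\beta D^2\theta-(\beta-\beta^2)\nabla\theta\otimes\nabla\theta/\theta$, this implies
\begin{equation}\label{HARN}
\beta^2\,\frac{\nabla\theta\otimes\nabla\theta}\theta\le D^2Z+\frac{\beta\theta}{2s}I .
\end{equation}

Let $w^k=w^k(\tau)$ and $\kappa=\kappa(\tau)$ be as in Lemma~\ref{LEM:APP}, and put $M:=\sum_kw^k\otimes w^k$. Then $\tr M=1-\kappa$. By \eqref{WEDGE}, every $p\in\R^d$ satisfies
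\begin{equation}\label{PMP}
|p|^2-p\cdot Mp=\kappa|p|^2+\sum_k|w^k\wedge p|^2\le C|\tau p|^2 .
\end{equation}
For any smooth periodic field $w$, integration by parts gives
\[
\iO(w\otimes w):D^2Z=\iO Z\big[(\Div w)^2-\tr\big((\nabla w)^2\big)\big]-2\iO\big((w\cdot\nabla)w\big)\cdot\nabla Z .
\]
As $\sum_k|w^k|^2=1-\kappa$, we can write
\[
\sum_k\big((w^k\cdot\nabla)w^k\big)\cdot p=\sum_k\big(w^k_ip_l-w^k_lp_i\big)\partial_iw^k_l-\tfrac12\,p\cdot\nabla\kappa .
\]
We have $|\nabla w^k|\le C|\nabla\tau|$ and $|\nabla\kappa|\le C|\det\tau||\nabla\tau|$. So by \eqref{WEDGE}, the last expression is bounded by $C|\nabla\tau||\tau p|$. Taking $p=\nabla Z$, we conclude that
\begin{equation}\label{MZ}
\iO M:D^2Z\le CR,\qquad\text{where}\quad R(s):=\iO\theta|\nabla\tau|^2+\frac{|\tau\nabla\theta|^2}\theta .
\end{equation}
We now contract \eqref{HARN} with $M$ and use \eqref{PMP} and \eqref{MZ}. Inserting the result into \eqref{HPRIME}, we arrive at
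\begin{equation}\label{MONO}
H_j'(s)\ge\frac1{2s}\iO\kappa\beta\theta-CR(s).
\end{equation}

\step{Step 4: Conclusion}
By \eqref{TAU} and \eqref{TANG}, we have $\int_{\eps^2}^1R\le C$. By Step~1, $H_0(\eps^2)\ge H_1(\eps^2)\ge-C$. For $j=1$, inequality \eqref{MONO} therefore gives $H_1(s)\ge-C$ on $[\eps^2,1]$, which is \eqref{ENT}.

For $j=0$, we have $\beta=1$. Also $H_0(1)\le C$, because $\theta_1\le C$. Lemma~\ref{LEM:APP} and the Cauchy--Schwarz inequality give
\[
\iO\kappa\theta\ge c\iO\frac{(G_s*\xi_-)^2}\theta\ge\frac c\Lambda\Big(\iO\xi_-\Big)^2 .
\]
Integrating \eqref{MONO} over $[\eps^2,1]$, we obtain $|\log\eps|\big(\iO\xi_-\big)^2\le C$.
\end{proof}

Propositions~\ref{PROP:POS} and~\ref{PROP:ENT} prove item (i) of Theorem~\ref{THM:STAT}.

\subsection{Passing to the limit at a fixed time}\label{SS:LIM}

By \eqref{TRANS} and the energy bound, a subsequence has the convergence properties in Theorem~\ref{THM:STAT}(ii), and $|\ph|=1$ almost everywhere. We disintegrate $V=\lambda\otimes\pi_x$, where $\lambda$ is the limit of $e_\eps\,dx$ and each $\pi_x$ is a probability measure on $\PP$. We put
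\[
\tau(x):=I-\int\Pi\,d\pi_x\in\mathcal K .
\]
The bound $\gamma(\nabla\Phi(\ph_\eps))\le e_\eps$ shows that $\ph\in BV(\Omega;\{\pm1\})$ and $\HH\res\Gamma(\ph)\le C\lambda$. Since $\xi_\eps\to0$ in $L^1$, the stress tensors converge to $\tau\lambda$. Hence \eqref{DIVS} yields \eqref{GT}. It remains to verify Definition~\ref{DEF}(i).

\step{Step 1: Positive density}
For each fixed $s\in(0,1]$, estimate \eqref{ENT} passes to the limit. With $\theta_s:=G_s*\lambda$, it reads
\[
\iO\int_{\R^d}G_1(y)\,\ell\big(\sqrt s\,\theta_s(x+\sqrt s\,y)\big)\,dy\,d\lambda(x)\le C .
\]
If $\lambda(B_r(x))=o(r^{d-1})$ as $r\to0$, then $\sqrt s\,\theta_s(x+\sqrt s\,y)\to0$ as $s\to0$, for every $y$. Since $\ell(0+)=\infty$, Fatou's lemma shows that such points $x$ form a $\lambda$-null set. Thus $\lambda$ is concentrated on the set where its upper $(d-1)$-density is positive. In particular, $\lambda$ is singular with respect to Lebesgue measure.

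\step{Step 2: Rectifiability}
We use the following result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite[Section~3]{ADHR}. Let $\mathsf S$ be a matrix-valued Radon measure whose divergence is a Radon measure. Assume that $d\mathsf S/d|\mathsf S|$ has rank at least $d-1$ at $|\mathsf S|$-almost every point. Then the restriction of $|\mathsf S|$ to the set where its upper $(d-1)$-density is positive is absolutely continuous with respect to $\HH$, and it is concentrated on a countably $(d-1)$-rectifiable set.

We apply this to $\mathsf S:=\tau\lambda-\ph mI\,dx$. By \eqref{GT}, $\Div\mathsf S=-\ph\nabla m\in L^2$. The two parts of $\mathsf S$ are mutually singular, so the rank condition follows from Lemma~\ref{LEM:APP}. As $\lambda\le C|\mathsf S|$, Step~1 gives
\[
\lambda=\vartheta\,\HH\res\Sigma
\]
for a countably rectifiable set $\Sigma\supset\Gamma(\ph)$ and a function $\vartheta>0$.

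\step{Step 3: Blow-up}
Passing to a further subsequence, we may assume that
\[
|\ph_\eps|\big(|\mu_\eps|+|\nabla\mu_\eps|\big)\,dx\to\omega_1,\qquad
\big(\eps^3|D^2\ph_\eps|^2+e_\eps L_\eps\big)\,dx\to\omega_2
\]
as measures. The first sequence is bounded in $L^{4/3}$, so $\omega_1$ is absolutely continuous. The measure $\omega_2$ is finite by Lemma~\ref{LEM:UNI}. Consequently, $\lambda$-almost every point $x_0$ has the following properties.
\begin{itemize}[topsep=0.5ex]
\item The blow-ups of $V$ at $x_0$ converge to $\vartheta_0\,\HH\res n^\perp\otimes\pi_{x_0}$, where $\vartheta_0:=\vartheta(x_0)$ and $n:=n(x_0)$.
\item We have $\omega_1(B_r(x_0))=o(r^{d-1})$ and $\omega_2(B_r(x_0))=O(r^{d-1})$.
\item The blow-ups of $\ph$ converge in $L^1_{\rm loc}$ to a function $\ph_\infty$. This function jumps between $\pm1$ across $n^\perp$ if $x_0\in\Gamma(\ph)$, and it is constant otherwise.
\end{itemize}
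Fix such a point. Blowing up \eqref{GT} shows that $\tau(x_0)\HH\res n^\perp$ is divergence free, that is, $\tau(x_0)n=0$. By Lemma~\ref{LEM:APP}, $\pi_{x_0}=\delta_n$.

Choose coordinates $x=(x',x_d)$ in which $n$ is the last unit vector, and write $\nu=(\nu',\nu_d)$. The functions $\ph_\eps(x_0+rx)$ and $r\mu_\eps(x_0+rx)$ solve \eqref{Sys2} with the parameter $\eps/r$. A diagonal argument gives rescaled solutions $(\ph_k,\mu_k)$ with parameters $\eps_k\to0$. Their energy measures converge to $\vartheta_0\HH\res n^\perp$. On the cylinder $D:=B'\times(-1,1)$, where $B'$ is the unit ball of $\R^{d-1}$, they satisfy
\begin{gather}
\int_D|\xi_k|+e_k|\nu_k'|+e_k\mathbf 1_{\{|x_d|>1/2\}}+|\ph_k-\ph_\infty|\to0,\label{B1}\\
\int_D|\ph_k|\big(|\mu_k|+|\nabla\mu_k|\big)\to0,\label{B2}\\
\int_D\eps_k^3|D^2\ph_k|^2+e_kL_k\le C_0 .\label{B3}
\end{gather}
Here $C_0$ may depend on $x_0$. The function $L_k$ is the rescaled weight. For each fixed $b>0$ and large $k$, it satisfies $L_k\ge\ell(b)$ on $\{\psi(\ph_k)\le b\}$.

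\step{Step 4: Selection of good lines}
We use the idea of Allard's strong constancy lemma \cite{Allard86}; see also \cite{DDG,DRP}. Let $\chi\in C_c^1(-1,1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put
\[
m_k(x'):=\int\chi(x_d)\,e_k(x',x_d)\,dx_d .
\]
Then $m_k\to\vartheta_0$ as measures on $B'$. For $i<d$, we have $|(S_k)_{ij}-e_k\delta_{ij}|\le Ce_k|\nu_k'|$. Hence \eqref{DIVS}, \eqref{B1} and \eqref{B2} give
\[
\nabla m_k=\Div Y_k+f_k\quad\text{in }B',\qquad\|Y_k\|_{L^1(B')}+\|f_k\|_{L^1(B')}\to0 .
\]
For $\eta\in C_c^\infty(B')$, it follows that
\[
\eta m_k=\Delta^{-1}\Div\Div(\eta Y_k)+\Delta^{-1}\Div\big(\eta f_k-Y_k\nabla\eta+m_k\nabla\eta\big).
\]
The first term tends to zero in distributions. By the weak $L^1$ estimate for singular integrals, it also tends to zero in measure. The second term is precompact in $L^1_{\rm loc}$, so it converges in $L^1_{\rm loc}$ to $\eta\vartheta_0$. Thus $m_k\to\vartheta_0$ in measure.

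By Chebyshev's inequality, we can now choose points $x_k'\in B'$ with the following properties. We have $m_k(x_k')\to\vartheta_0$. The function $v_k:=\ph_k(x_k',\cdot)$ belongs to $H^2(-1,1)$. Finally, \eqref{B1} and \eqref{B3} hold with $D$ replaced by the segment $\{x_k'\}\times(-1,1)$, and with a larger constant $C_0$.

\step{Step 5: Counting transitions}
As $A$ is even, we have $\eps_k|A(\nabla\ph_k)-A(n)(\partial_d\ph_k)^2|\le Ce_k|\nu_k'|$. With $\gamma_0:=\gamma(n)$, we therefore get
\begin{equation}\label{ONED}
\int_{-1}^1\Big|\frac{\eps_k}2\gamma_0^2\,v_k'^2-\frac{\psi(v_k)}{\eps_k}\Big|\to0,\qquad
\int_{-1}^1\Big|e_k(x_k',\cdot)-\gamma_0\sqrt{2\psi(v_k)}\,|v_k'|\Big|\to0 .
\end{equation}
Choose $\alpha_k^-\in(-\frac34,-\frac12)$ and $\alpha_k^+\in(\frac12,\frac34)$ such that $v_k(\alpha_k^\pm)$ converges to the value of $\ph_\infty$ on the corresponding side. Let $I_k:=(\alpha_k^-,\alpha_k^+)$. Then $\int_{I_k}e_k\to\vartheta_0$.

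Fix $b\in(0,\frac14)$. We claim that for large $k$, $v_k$ has no critical point $\alpha\in I_k$ with $\psi(v_k(\alpha))\ge b$. Suppose it had one, and set $\bar v(z):=v_k(\alpha+\eps_kz)$. Then $\bar v'(0)=0$, and $\int|\bar v''|^2\le C_0$ by \eqref{B3}. Hence $|\bar v'(z)|^2\le C_0|z|$. On an interval around $0$, the quantity $\psi(\bar v)-\frac12\gamma_0^2\bar v'^2$ is then bounded below by a positive constant. Neither the interval nor the constant depends on $k$. This contradicts the first limit in \eqref{ONED}.

Thus $v_k$ is strictly monotone on each component of $I_k\cap\{\psi(v_k)>b\}$, and $\psi(v_k)=b$ at both endpoints of the component. So $v_k$ maps each component onto the interval $J_b:=\{r\in(-1,1):\psi(r)>b\}$. The number $N_k$ of components is odd if $\ph_\infty$ jumps, and it is even otherwise. By \eqref{B3}, the rest of $I_k$ carries energy at most $C_0/\ell(b)$. The second limit in \eqref{ONED} now gives
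\[
\limsup_{k\to\infty}\Big|\vartheta_0-\gamma_0N_k\int_{J_b}\sqrt{2\psi}\,\Big|\le\frac{C_0}{\ell(b)} .
\]
Letting $b\to0$, we conclude that $\vartheta_0=c_0N\gamma(n)$ for a positive integer $N$, which is odd exactly when $x_0\in\Gamma(\ph)$. This proves Theorem~\ref{THM:STAT}. \qed

\subsection{Passing to the limit in the evolution}

We turn to Theorem~\ref{THM:DYN}. From now on, constants may depend on $T$ and on the quantities in (A1)--(A4). By \eqref{EDI}, estimate \eqref{TRANS} holds at every time, and $\nabla\mu_\eps$ is bounded in $L^2(Q)$.

We bound the mean value $\bar\mu_\eps$ as in \cite{Chen}. Since $\|\ph_\eps^2-1\|_1\le C\sqrt\eps$, assumption (A4) gives $\|\ph_\eps-\bar\ph_\eps\|_2\ge c$ for small $\eps$. By \eqref{TRANS}, we can fix $s>0$ such that the field
\[
X:=\nabla\Delta^{-1}(G_s*\ph_\eps-\bar\ph_\eps)
\]
satisfies $\iO\ph_\eps\Div X\ge c$ and $\|X\|_{C^1}\le C$. Testing \eqref{DIVS} with $X$ gives
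\[
\bar\mu_\eps\iO\ph_\eps\Div X=\iO S_\eps:\nabla X-\iO\ph_\eps\Div\big((\mu_\eps-\bar\mu_\eps)X\big).
\]
Hence $|\bar\mu_\eps|\le C(1+\|\nabla\mu_\eps\|_2)$, and $\mu_\eps$ is bounded in $L^2(0,T;H^1(\Omega))$.

By \eqref{Sys1}, the functions $\ph_\eps$ are uniformly H\"older continuous in time with values in $H^1(\Omega)^*$. By \eqref{TRANS}, they take values in a fixed compact subset of $L^2(\Omega)$. The theorems of Arzel\`a--Ascoli, Banach--Alaoglu and Helly give a subsequence along which $\ph_\eps$, $\mu_\eps$ and $E_\eps(\ph_\eps(t))$ converge as stated in (i). As in Subsection~\ref{SS:LIM}, $\ph(t)\in BV(\Omega;\{\pm1\})$ for every $t$. Relations \eqref{WF1} and \eqref{WF3} follow from \eqref{Sys1} and \eqref{EDI}.

Let $\Lambda\ge\max\{1,E_0\}$. The set of times with $\|\mu_\eps(t)\|_{H^1}>\Lambda$ has measure at most $C\Lambda^{-2}$, and at these times $\iO|\xi_\eps|\le E_0$. At almost all other times, Theorem~\ref{THM:STAT}(i) applies. Thus $\limsup_{\eps\to0}\|\xi_\eps\|_{L^1(Q)}\le C\Lambda^{-2}$, and so $\xi_\eps\to0$ in $L^1(Q)$.

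Finally, we use the fundamental theorem on Young measures \cite{Balder} in the following form. Let $y_k$ be measurable maps from $(0,T)$ into a Polish space. Suppose that $\sup_k\int_0^T\Theta(y_k)<\infty$ for some $\Theta\ge0$ with compact sublevel sets. Then a subsequence generates a Young measure $(P_t)$. For almost all $t$, the measure $P_t$ is concentrated on the cluster points of $(y_k(t))$.

We apply this to
\[
y_\eps(t):=\big(V_\eps(\ph_\eps(t)),\,\mu_\eps(t),\,\|\mu_\eps(t)\|_{H^1}\big)\in\mathcal M\times L^2(\Omega)\times[0,\infty).
\]
Here $\mathcal M$ is the compact metrizable space of varifolds of mass at most $E_0$, and $\Theta(V,m,r):=\|m\|_{H^1}^2+r^2$. A cluster point $(V,m,r)$ is a limit along a subsequence on which $\mu_\eps(t)$ is bounded in $H^1(\Omega)$. By Theorem~\ref{THM:STAT}(ii), $(V,m)$ is an integral pair for $\ph(t)$. Its mass is $\mathcal E(t)$, and this is at least $E(\ph(t))$ because $N\ge1$ on $\Gamma(\ph(t))$.

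Set $V_t:=\int V\,dP_t$. The maps $y_\eps$ are bounded in $L^2$ in time, hence equi-integrable. Therefore $V_\eps(\ph_\eps(t))\,dt\to V_t\,dt$ and $\mu(t)=\int m\,dP_t$. This proves (iii) and completes (i). Since \eqref{GT} is linear in $(V,m)$, integrating it with respect to $P_t$ gives \eqref{WF2}. Theorem~\ref{THM:DYN} is proved. \qed

\section*{Appendix: Averages of anisotropic projections}
\renewcommand\thesection{A}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We collect here the linear algebra used above. The first assertion is the atomic condition for hypersurfaces \cite{DDG}. We write $\adj\tau$ for the adjugate of $\tau$, so that $(\adj\tau)\tau=(\det\tau)I$, and $|\cdot|$ for the Frobenius norm. For vectors, $|w\wedge p|^2=|w|^2|p|^2-(w\cdot p)^2$.

\begin{lemma}\label{LEM:APP}
Assume \textup{(A2)}. Let $\mathcal K$ be the compact convex set of matrices $\tau=I-\int\Pi\,d\pi$, where $\pi$ is a nonnegative measure on $\PP$ of mass $1-\varsigma\le1$.
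\begin{enumerate}[label=\textup{(\roman*)},topsep=0.5ex]
\item If $\tau p=0$ for a unit vector $p$, then $\pi=\delta_p$. In particular, every $\tau\in\mathcal K$ has rank at least $d-1$.
\item Let $w^1,\dots,w^d$ be the columns of $\big(|\adj\tau|^2+(\det\tau)^2\big)^{-1/2}\adj\tau$, and let
\[
\kappa:=\frac{(\det\tau)^2}{|\adj\tau|^2+(\det\tau)^2}.
\]
These are smooth functions of $\tau$ near $\mathcal K$. They satisfy $\sum_k|w^k|^2=1-\kappa$, $\kappa\ge c\varsigma^2$ and
\begin{equation}\label{WEDGE}
|w^k\wedge p|+|\det\tau||p|\le C|\tau p|\qquad\text{for all }p\in\R^d .
\end{equation}
\end{enumerate}
The constants depend only on $A$.
\end{lemma}

\begin{proof}
Since $\gamma$ is even and convex, we have $\gamma(\Pi(\nu)p)=|\gamma'(\nu)\cdot p|\le\gamma(p)$. By strict convexity of the unit ball, equality holds only if $p$ is parallel to $\nu$. Hence
\begin{equation}\label{NORM}
\gamma(\tau p)\ge\varsigma\,\gamma(p)+\int\big(\gamma(p)-|\gamma'(\nu)\cdot p|\big)\,d\pi(\nu),
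\end{equation}
and (i) follows.

Let $s_1\le\dots\le s_d$ be the singular values of $\tau$. By (i) and compactness, $c\le s_2\le s_d\le C$ on $\mathcal K$. In particular, $\adj\tau\ne0$, which gives the smoothness in (ii). By \eqref{NORM}, $s_1\ge c\varsigma$, and therefore $\kappa\ge c\varsigma^2$.

To prove \eqref{WEDGE}, we use an orthonormal basis of right singular vectors of $\tau$. In this basis, $s_1|p_1|\le|\tau p|$, and $|p_i|\le C|\tau p|$ for $i\ge2$. The $i$-th component of each column of $\adj\tau$ is at most $\prod_{l\ne i}s_l$ in modulus. Hence $|w^k_i|\le Cs_1$ for $i\ge2$. It follows that every product $w^k_ip_l$ with $i\ne l$ is bounded by $C|\tau p|$, and so is $|w^k\wedge p|$. Finally, $|\det\tau||p|=|(\adj\tau)\tau p|\le C|\tau p|$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{ABC} N.~D. Alikakos, P.~W. Bates and X.~Chen. Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \emph{Arch. Rational Mech. Anal.} 128 (1994).

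\bibitem{Allard74} W.~K. Allard. A characterization of the area integrand. \emph{Symposia Mathematica} XIV (1974).

\bibitem{Allard86} W.~K. Allard. An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled. \emph{Proc. Sympos. Pure Math.} 44 (1986).

\bibitem{ADMS} C.~A. Antonini, A.~De~Rosa, M.~Morini and S.~Stuvard. Elliptic regularization for anisotropic mean curvature flow. arXiv:2611.27789 (2026).

\bibitem{ADHR} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch and F.~Rindler. Dimensional estimates and rectifiability for measures satisfying linear PDE constraints. \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{Balder} E.~J. Balder. Lectures on Young measure theory and its applications in economics. \emph{Rend. Istit. Mat. Univ. Trieste} 31, suppl.~1 (2000).

\bibitem{BCT} J.~Bennett, A.~Carbery and T.~Tao. On the multilinear restriction and Kakeya conjectures. \emph{Acta Math.} 196 (2006).

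\bibitem{Brezis} H.~Br\'ezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem{ChenLan} L.~Chen and J.~Lan. Multiplicity one for strictly stable anisotropic Allen--Cahn minimal hypersurfaces. arXiv:2610.06981 (2026).

\bibitem{Chen} X.~Chen. Global asymptotic limit of solutions of the Cahn--Hilliard equation. \emph{J. Differential Geom.} 44 (1996).

\bibitem{CNP} M.~Cicalese, Y.~Nagase and G.~Pisante. The Gibbs--Thomson relation for non homogeneous anisotropic phase transitions. \emph{Adv. Calc. Var.} 3 (2010).

\bibitem{CFV} M.~Cozzi, A.~Farina and E.~Valdinoci. Gradient bounds and rigidity results for singular, degenerate, anisotropic partial differential equations. \emph{Comm. Math. Phys.} 331 (2014).

\bibitem{DDG} G.~De~Philippis, A.~De~Rosa and F.~Ghiraldin. Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies. \emph{Comm. Pure Appl. Math.} 71 (2018).

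\bibitem{DPR} G.~De~Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.} 184 (2016).

\bibitem{DRP} A.~De~Rosa and A.~Pigati. Anisotropic min-max via phase transitions. Preprint (2025).

\bibitem{EP} C.~Elbar and A.~Poiatti. Weak solutions and sharp interface limit of the anisotropic Cahn--Hilliard equation with disparate mobility and inhomogeneous potential. Preprint (2025).

\bibitem{GKS} H.~Garcke, P.~Knopf and A.~Signori. The anisotropic Cahn--Hilliard equation with degenerate mobility: Existence of weak solutions. arXiv preprint (2025).

\bibitem{GK} H.~Garcke and C.~Kraus. An anisotropic, inhomogeneous, elastically modified Gibbs--Thomson law as singular limit of a diffuse interface model. \emph{Adv. Math. Sci. Appl.} 20 (2010).

\bibitem{GR} L.~Gennaioli and F.~Rindler. Concentration phenomena and the vanishing mass conjecture. Preprint (2025).

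\bibitem{Hamilton} R.~S. Hamilton. A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem{HS} S.~Hensel and K.~Stinson. Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{HT} J.~E. Hutchinson and Y.~Tonegawa. Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{Calc. Var. Partial Differential Equations} 10 (2000).

\bibitem{LSU} T.~Laux, K.~Stinson and C.~Ullrich. Diffuse-interface approximation and weak--strong uniqueness of anisotropic mean curvature flow. \emph{European J. Appl. Math.} 36 (2025).

\bibitem{LS} S.~Luckhaus and T.~Sturzenhecker. Implicit time discretization for the mean curvature flow equation. \emph{Calc. Var. Partial Differential Equations} 3 (1995).

\bibitem{Modica} L.~Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. \emph{Comm. Pure Appl. Math.} 38 (1985).

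\bibitem{Pego} R.~L. Pego. Front migration in the nonlinear Cahn--Hilliard equation. \emph{Proc. Roy. Soc. London Ser. A} 422 (1989).

\bibitem{Roger} M.~R\"oger. Existence of weak solutions for the Mullins--Sekerka flow. \emph{SIAM J. Math. Anal.} 37 (2005).

\bibitem{RT} M.~R\"oger and Y.~Tonegawa. Convergence of phase-field approximations to the Gibbs--Thomson law. \emph{Calc. Var. Partial Differential Equations} 32 (2008).

\bibitem{TC} J.~E. Taylor and J.~W. Cahn. Linking anisotropic sharp and diffuse surface motion laws via gradient flows. \emph{J. Statist. Phys.} 77 (1994).

\bibitem{Ton} Y.~Tonegawa. A diffused interface whose chemical potential lies in a Sobolev space. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005).

\end{thebibliography}

\end{document}
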